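\documentclass[11pt]{article}

\usepackage[top=1in, bottom=1.25in, left=0.9in, right=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[linesnumbered,lined,ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\bA}{\bm{A}}
\newcommand{\bB}{\bm{B}}
\newcommand{\bI}{\bm{I}}
\newcommand{\bW}{\bm{W}}
\newcommand{\bY}{\bm{Y}}
\newcommand{\bPi}{\bm{\Pi}}
\newcommand{\bD}{\bm{\Delta}}
\newcommand{\ba}{\bm{a}}
\newcommand{\bg}{\bm{g}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
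\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\m}{\bm{m}}
\newcommand{\bxi}{\bm{\xi}}
\newcommand{\bS}{\bm{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GOE}{\mathsf{GOE}}
\newcommand{\normal}{\mathsf{N}}
\newcommand{\Par}{\mathsf{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\salg}{\mathrm{alg}}
\newcommand{\ob}{\bar{\beta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Sampling from the Sherrington-Kirkpatrick Gibbs measure\\ at all temperatures via sequential pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gibbs measure $\mu$ of the zero-field Sherrington-Kirkpatrick model can be sampled in polynomial time at inverse temperatures $\beta\le 1$. We give sampling algorithms for every $\beta$. The first has complexity $O(n^2)$, and its output law $\mu^{\salg}$ satisfies $\KL(\mu\|\mu^{\salg})+\KL(\mu^{\salg}\|\mu)\le \eps n$ on average over the disorder, for any fixed $\eps>0$. The second runs in time $\exp(O(n^{3/4}))$, samples from $\mu$ to within $e^{-\sqrt n}$ in total variation, and computes the partition function to the same relative accuracy. A variant running in time $\exp(O(n^{19/20}))$ works uniformly over $\beta\in(0,\infty]$, and in particular finds the exact ground state.

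The algorithms fix the spins one at a time, following a Parisi martingale that is driven by matrix-vector products. This yields a distribution with computable probabilities and nearly optimal free energy. Running the procedure on perturbed copies of the disorder covers the Gibbs measure, and importance resampling removes the remaining error.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\bA\sim\GOE(n)$ be a symmetric matrix with independent entries $A_{ij}\sim\normal(0,1/n)$ for $i<j$ and $A_{ii}\sim\normal(0,2/n)$. The Sherrington-Kirkpatrick (SK) measure on $\Sigma_n=\{-1,+1\}^n$ at inverse temperature $\beta>0$ is
\begin{equation}\label{eq:sk}
\mu_{\bA}(\bx)=\frac{e^{H_{\bA}(\bx)}}{Z(\bA)}\,,\qquad H_{\bA}(\bx)=\frac{\beta}{2}\la\bx,\bA\bx\ra\,,\qquad Z(\bA)=\sum_{\bx\in\Sigma_n}e^{H_{\bA}(\bx)}\,.
\end{equation}
We want a randomized algorithm whose output law $\mu^{\salg}_{\bA}$, given the input $\bA$, is close to $\mu_{\bA}$ for most $\bA$.

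El Alaoui, Montanari and Sellke \cite{EMS22} solved this problem for $\beta<1/2$, in normalized Wasserstein distance and with complexity $O(n^2)$. Celentano \cite{Cel24} extended their guarantee to $\beta<1$. Polynomial-time sampling in total variation was known for $\beta<1/4$ \cite{BB19,EKZ22}. It was pushed to $\beta=1/2$ and slightly beyond in \cite{AKV24,DLSS26,Wan26,BLO26}, and then to all $\beta<1$ in \cite{LSS26,HLY26,DHMR26,OAIgap}. Glauber dynamics also mixes in polynomial time at $\beta=1$ \cite{OAIcrit}. For $\beta<1$, the partition function can be approximated in polynomial time \cite{HLMM26}.

For $\beta>1$ there are several obstructions. Algorithms that are stable under perturbations of $\bA$ cannot sample in Wasserstein distance \cite[Theorem 2.6]{EMS22}, and Glauber dynamics needs time at least $\exp(n^{1/10000})$ even from a typical starting point \cite{OAIbar}. On the positive side, incremental algorithms find approximate maximizers of $H_{\bA}$ when the support of the Parisi measure has no gaps \cite{Sub21,Mon21,EMS21}; see also \cite{HCKO26}. Lopatto \cite{Lop26} recently proved that there are no gaps for any $\beta>1$. Using this, OpenAI \cite{OAItyp} showed that Glauber dynamics mixes in time $\exp(n^{1-1/40000000})$ when started from a typical configuration of $\mu_{\bA}$. That theorem assumes a Gibbs sample is already at hand. We are not aware of an earlier result, at any $\beta>1$, that samples in total variation or Wasserstein distance in time $e^{o(n)}$.

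Our plan is to construct a distribution that is easy to sample and to evaluate, and to use it as a proposal for importance sampling. There are two difficulties.
\begin{itemize}
\item \emph{Free energy.} The proposal needs nearly the entropy of $\mu_{\bA}$ as well as its energy. We run an incremental algorithm in the style of \cite{Mon21} up to the top of the Parisi support. We then continue it while pinning spins at random times, as in sequential sampling \cite{JVV86}. The resulting law $\nu$ has an explicit product formula and satisfies $\E\,\KL(\nu\|\mu_{\bA})=O(\sqrt n)$.
\item \emph{Coverage.} Such a bound still allows $\nu$ to miss the few states that carry most of $\mu_{\bA}$. We therefore run the algorithm on many noisy copies of $\bA$. The law of $\bA$ given a Gibbs sample is strongly log-concave, and this forces the resulting proposals to cover $\mu_{\bA}$.
\end{itemize}
We obtain three results.
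\begin{description}
\item[Sampling in relative entropy for all $\beta$.] With complexity $O(n^2)$, we sample from a law within relative entropy $\eps n$ of $\mu_{\bA}$, in both directions. In polynomial time, $\eps n$ improves to $O(n^{3/4})$.
\item[Sampling in total variation for all $\beta$.] In time $\exp(O(n^{3/4}))$, we sample from $\mu_{\bA}$ and compute $Z(\bA)$ with error $e^{-\sqrt n}$.
\item[Uniformity down to zero temperature.] In time $\exp(O(n^{19/20}))$, we sample in total variation for $\beta\in(0,\infty]$ depending arbitrarily on $n$.
\end{description}

The closest earlier work is \cite{OAItyp}, which contains two ideas that we use. The first is a version of the algorithm of \cite{Mon21} with orthogonalized queries, analyzed by exact Gaussian conditioning as in \cite{Bol14}. In \cite{OAItyp} it serves as a proof device, and its relative entropy with respect to $\mu_{\bA}$ is bounded by $2n^{1-c}$ for $c\le 1/200$. The second is to reverse this entropy bound by combining conditional log-concavity with Gaussian smoothing. The new ingredients here are the pinning scheme, which makes the probabilities computable; a martingale computation of the energy, which gives error $O(\sqrt n)$ with explicit dependence on $\beta$; and a covering estimate for individual runs of the algorithm, which is what importance sampling requires.

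Section \ref{sec:main} describes the algorithms and states the results. Section \ref{sec:scalar} studies the one-dimensional martingale behind them. Section \ref{sec:analysis} proves the relative entropy guarantee, and Section \ref{sec:tv} the two total variation guarantees.

\section{Main results}\label{sec:main}

\subsection{Sampling in relative entropy for all $\beta$}

\subsubsection{The pinned Parisi martingale}

For a probability measure $\zeta$ on $[0,1]$, write $\zeta(u)=\zeta([0,u])$. Let $\Phi$ solve the Parisi equation
\begin{equation}\label{eq:pde}
\partial_u\Phi+\frac{\beta^2}{2}\big(\Phi_{zz}+\zeta(u)\Phi_z^2\big)=0\,,\qquad \Phi(1,z)=\log(2\cosh z)\,,
\end{equation}
and set $\Par=\Phi(0,0)-\frac{\beta^2}{2}\int_0^1u\,\zeta(u)\,\de u$. From now on $\zeta$ is the Parisi measure, i.e., the minimizer of $\Par$, which is $\delta_0$ for $\beta\le1$. We denote by $q$ the largest point of its support. Given a standard Brownian motion $B$, define
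\begin{equation}\label{eq:sde}
\de X_u=\beta^2\zeta(u)\Phi_z(u,X_u)\,\de u+\beta\,\de B_u\,,\quad X_0=0\,,\qquad M_u=\Phi_z(u,X_u)\,,\qquad \Gamma(u)=\E M_u^2\,.
\end{equation}
Let $\tau\in[0,1]$ be a random time, independent of $B$, with
\begin{equation}\label{eq:clock}
\P(\tau>u)=p(u):=\frac{1-u}{1-\Gamma(u)}\,.
\end{equation}
Section \ref{sec:scalar} shows that this is a valid tail function. Let $U$ be an independent uniform variable on $[0,1]$. Put $x=+1$ if $U\le(1+M_\tau)/2$ and $x=-1$ otherwise. The \emph{pinned martingale} is
\begin{equation}\label{eq:pinned}
N_u=M_u\one\{u<\tau\}+x\,\one\{u\ge\tau\}\,.
\end{equation}
The law of $\tau$ is chosen so that $\E N_u^2=1-p(u)(1-\Gamma(u))=u$ for all $u\in[0,1]$.

\subsubsection{Sampling via sequential pinning}

Fix an integer $K$ with $2\le K\le\sqrt n$, and let $\delta=1/K$ and $u_k=k\delta$. Algorithm \ref{alg:pin} runs $n$ copies of $N$, whose Brownian increments come from multiplying $\bA$ by the latest increment of the process.

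\begin{algorithm}
\DontPrintSemicolon
\caption{{\sc Sequential pinning}}\label{alg:pin}
\KwIn{Data $\bA\in\R^{n\times n}$, parameters $\beta,K$.}
Draw the seed $\omega$, consisting of the following independent objects: a diagonal matrix $\bS$ of uniform signs, vectors $\bxi_1,\dots,\bxi_K\sim\normal(0,\bI_n)$, times $\tau_1,\dots,\tau_n$ with law \eqref{eq:clock}, and a Brownian bridge for each coordinate on each interval $[u_{k-1},u_k]$.\;
Replace $\bA$ by $\bS\bA\bS$. Set $\m_0=\bB(0)=0$ and $\bPi_0=\bI_n$.\;
\For{$k=1,\dots,K$}{
$\bv_k=\bPi_{k-1}\m_{k-1}/\|\bPi_{k-1}\m_{k-1}\|$, \quad $\bPi_k=\bPi_{k-1}-\bv_k\bv_k^\top$.\;
$\bg_k=\sqrt n\,\bPi_k\bA\bv_k+(\bI_n-\bPi_k)\bxi_k$.\;
Set $\bB(u_k)=\bB(u_{k-1})+\sqrt\delta\,\bg_k$ and interpolate using the bridges.\;
For each $i$, advance \eqref{eq:sde} and \eqref{eq:pinned} to time $u_k$, using $B_i$, $\tau_i$ and an independent uniform $U_i$. Let $m_{k,i}$ be the resulting value of $N_{u_k}$.\;
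}
\Return{$\bS\m_K\in\Sigma_n$}
\end{algorithm}

If $\bPi_{k-1}\m_{k-1}=0$, as happens for $k=1$, we pick a unit vector $\bv_k$ in the range of $\bPi_{k-1}$ by a fixed rule. The variables $U_i$ are not part of the seed. We write $\nu_{\bA,\omega}$ for the law of the output given $\bA$ and $\omega$.

Our first sampler has one more parameter $s\in(0,1)$. It draws an independent $\bW\sim\GOE(n)$ and runs Algorithm \ref{alg:pin} on
\begin{equation}\label{eq:noise}
\bA'=(1-s)\bA+\sqrt{2s-s^2}\,\bW\,.
\end{equation}

We count real arithmetic, elementary functions, and Gaussian or uniform draws at unit cost. The diffusions are simulated by an Euler scheme, as described in Appendix \ref{app:euler}. This uses finite tables of $\Phi_z$, $\zeta$ and $p$, which depend on $(\beta,K)$ but not on $\bA$. We regard these tables as precomputed, as is done for the scalar quantities in \cite{Mon21,EMS22}.

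\subsubsection{Theoretical guarantee}

Throughout, $\ob=\max(\beta,1)$, and $C$ denotes a universal constant that may change from line to line.

\begin{theorem}\label{thm:kl}
Let $\beta>0$, $2\le K\le\sqrt n$ and $s=K^{-1/2}$. Let $\mu^{\salg}_{\bA}$ be the law, given $\bA$, of the output of Algorithm \ref{alg:pin} on the matrix \eqref{eq:noise}. Then
\begin{equation}
\E\Big[\KL\big(\mu_{\bA}\,\|\,\mu^{\salg}_{\bA}\big)+\KL\big(\mu^{\salg}_{\bA}\,\|\,\mu_{\bA}\big)\Big]\le\frac{C\ob^4\,n}{\sqrt K}\,.
\end{equation}
For fixed $\beta$, the complexity is $O(Kn^2+K^Cn)$. In particular, error $\eps n$ is achieved with complexity $O(n^2)$ for any fixed $\eps>0$, and error $O(n^{3/4})$ is achieved in polynomial time.
\end{theorem}

\begin{remark}
A relative entropy bound of $\eps n$ does not in general imply a Wasserstein bound, so Theorem \ref{thm:kl} is consistent with the hardness result of \cite{EMS22}. It does imply that a set whose probability is at most $e^{-tn}$ under one of the two measures, with $t\gg\eps$, typically has small probability under the other.
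\end{remark}

\subsection{Sampling in total variation for all $\beta$}

The probabilities $\nu_{\bA,\omega}(\bx)$ can be computed at the cost of one run of Algorithm \ref{alg:pin} (Proposition \ref{prop:forward}). We can therefore apply importance resampling \cite{Rub88}, as in Algorithm \ref{alg:tv}.

\begin{algorithm}
\DontPrintSemicolon
\caption{{\sc Sampling in total variation}}\label{alg:tv}
\KwIn{Data $\bA\in\R^{n\times n}$, parameters $(\beta,K,s,J,J')$.}
Draw $J$ independent pairs $(\bA'_j,\omega_j)$, with $\bA'_j$ as in \eqref{eq:noise}. Let $\bar\nu=J^{-1}\sum_{j\le J}\nu_{\bA'_j,\omega_j}$.\;
Draw $\bx^1,\dots,\bx^{J'}$ independently from $\bar\nu$, and compute the weights $e^{H_{\bA}(\bx^j)}/\bar\nu(\bx^j)$.\;
Choose $\bx^{\salg}$ among the $\bx^j$ with probability proportional to its weight.\;
\Return{$\bx^{\salg}$ and the average weight $\widehat Z$}
\end{algorithm}

\begin{theorem}\label{thm:tv}
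For every $\beta>0$ there is an algorithm with complexity $\exp(C\ob^3n^{3/4})$ that outputs $\bx^{\salg}\sim\mu^{\salg}_{\bA}$ and a number $\widehat Z$ such that
\begin{equation}
\E\,\TV\big(\mu^{\salg}_{\bA},\mu_{\bA}\big)\le e^{-\sqrt n}\,,\qquad \E\,\Big|\frac{\widehat Z}{Z(\bA)}-1\Big|\le e^{-\sqrt n}\,.
\end{equation}
For fixed $\beta$ and large $n$, it is Algorithm \ref{alg:tv} with suitable parameters.
\end{theorem}

The next result removes the dependence on the temperature. For $\beta=\infty$, we let $\mu_{\bA}$ be uniform on the maximizers of $\la\bx,\bA\bx\ra$ over $\Sigma_n$.

\begin{theorem}\label{thm:uniform}
There is an algorithm with complexity $\exp(Cn^{19/20})$, for all $\beta\in(0,\infty]$, such that
\begin{equation}
\lim_{n\to\infty}\ \sup_{\beta\in(0,\infty]}\E\,\TV\big(\mu^{\salg}_{\bA},\mu_{\bA}\big)=0\,.
\end{equation}
In particular, it finds an exact ground state of the SK model with probability $1-o_n(1)$.
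\end{theorem}

\begin{remark}
The gain over earlier work is for $\beta>1$. For $\beta\le1$, the algorithms cited in the introduction are faster than Theorem \ref{thm:tv}. We do not determine the optimal running time for $\beta>1$. Free energy barriers in the SK model are predicted to be of order $n^{1/3}$ \cite{RM89}, so the exponent $3/4$ is probably not optimal. It results from balancing two pairs of errors. The first pair, $n/K$ and $K$, gives $D\asymp\sqrt n$ in Proposition \ref{prop:forward}. The second is $sn$ and $D/s$ in Proposition \ref{prop:cover}.
\end{remark}

\subsection{Notations}

We write $\|\cdot\|$ for the Euclidean norm of a vector, and $\|\cdot\|_{L^2}$ for the $L^2$ norm of a random variable. The entropy of a sign with mean $m$ is $h(m)=-\frac{1+m}{2}\log\frac{1+m}{2}-\frac{1-m}{2}\log\frac{1-m}{2}$. For $1\le k\le K$ we set $\ell_k=K-k+1$, so that $1-u_{k-1}=\ell_k/K$.

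\section{Properties of the pinned martingale}\label{sec:scalar}

We use the following known results. Part (b) and the identity in part (c) are from \cite{AC15,JT17}, and are collected in \cite[Section 2]{Lop26}.

\begin{theorem}\label{thm:known}
\emph{(a)} (Guerra \cite{Gue03}.) For every $n$, $\E\log Z(\bA)\le n\Par$.

\emph{(b)} The function $\Phi(u,\cdot)$ is even, with $|\Phi_z|<1$ and $0<\Phi_{zz}\le1$, and its spatial derivatives of positive order are bounded and continuous. We have $\de M_u=\beta\Phi_{zz}(u,X_u)\,\de B_u$, and the process $\Phi_{zz}(u,X_u)$ has drift $-\beta^2\zeta(u)\Phi_{zz}(u,X_u)^2$. Moreover $\Gamma\in C^1([0,1])$ and $\Gamma'(u)=\beta^2\,\E\,\Phi_{zz}(u,X_u)^2$.

\emph{(c)} We have $\Gamma(u)=u$ on the support of $\zeta$. For $\beta>1$, this support is an interval $[0,q]$ with $0<q<1$ (Lopatto \cite[Theorem 1.1]{Lop26}).
\end{theorem}

For $u\ge q$ we have $\zeta(u)=1$. Hence $\Phi(u,z)=\log(2\cosh z)+\beta^2(1-u)/2$, $M_u=\tanh X_u$, and $\de M_u=\beta(1-M_u^2)\,\de B_u$ on $[q,1]$.

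The first claim of the next lemma also appears in \cite[Section 3]{OAItyp}, and the factorization of the density comes from \cite{Lop26}. We include a short proof.

\begin{lemma}\label{lem:slope}
We have $\Gamma'\le1$ on $[0,1]$. If $\beta>1$, then $\E\,h(M_q)\le C/\beta^2$.
\end{lemma}
\begin{proof}
For $\beta\le1$ the first claim follows from $\Phi_{zz}\le 1$. Let $\beta>1$, so that $\Gamma'=1$ on $[0,q]$, and fix $u\ge q$. By Girsanov's theorem and \eqref{eq:pde}, the law of $(X_v)_{v\le u}$ has density
\[
\exp\Big\{\int_0^u\zeta(v)\,\de\Phi(v,\beta B_v)\Big\}=\exp\Big\{\Phi(u,\beta B_u)-\int\Phi(v,\beta B_v)\,\zeta(\de v)\Big\}
\]
with respect to the law of $\beta B$. Therefore $X_u$ has density $\rho_u(z)\cosh z$, where
\[
\rho_u(z)\ \propto\ e^{-z^2/(2\beta^2u)}\ \E\exp\Big\{-\int\Phi\big(v,\,vz/u+\beta B^\circ_v\big)\,\zeta(\de v)\Big\}
\]
and $B^\circ$ is a Brownian bridge on $[0,u]$. Each $\Phi(v,\cdot)$ is even and convex. By Pr\'ekopa's theorem, applied to finitely supported approximations of $\zeta(\de v)$, the function $\rho_u$ is even and log-concave. In particular it is nonincreasing in $|z|$.

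On $[q,1]$ we have $\Gamma'(u)=\beta^2\E(1-M_u^2)^2$, so It\^o's formula gives
\[
\Gamma''(u)=\beta^4\,\E\big[4(1-M_u^2)^2-6(1-M_u^2)^3\big]=\beta^4\int_\R\rho_u(z)\big(4\sech^3z-6\sech^5z\big)\,\de z\,.
\]
The last factor is negative for $|z|<z_0$ and positive for $|z|>z_0$, where $\sech^2z_0=2/3$. Its integral is $2\pi-9\pi/4<0$. Thus $\Gamma''(u)\le-\beta^4\rho_u(z_0)\pi/4\le0$, which proves the first claim.

For the second, note that $\int_0^ah(\tanh z)\cosh z\,\de z\le C\int_0^a\sech^3z\,\de z$ for all $a>0$, since both integrals are comparable to $\min(a,1)$. The function $\rho_q$ is a mixture of indicators of centered intervals. Hence $\E\,h(M_q)\le C\,\E\sech^4X_q=C\,\Gamma'(q)/\beta^2=C/\beta^2$.
\end{proof}

The lemma gives $\Gamma(u)\le u$. For $u<1$ it follows that
\[
\frac{p'(u)}{p(u)}=\frac{\Gamma'(u)}{1-\Gamma(u)}-\frac1{1-u}\le0\,.
\]
Also $p=1$ on $[0,q]$, and $p(1)=0$ because $\Gamma(1)<1$. So $\tau$ is well defined and $q\le\tau\le1$.

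Let $\cG_u$ be generated by $(B_v)_{v\le u}$, $\one\{\tau\le u\}$ and $(\tau,U)\one\{\tau\le u\}$. We can write
\begin{equation}\label{eq:Ndecomp}
N_u=M_{u\wedge\tau}+(x-M_\tau)\one\{\tau\le u\}\,,\qquad \E[x-M_\tau\,|\,B,\tau]=0\,.
\end{equation}
Hence $N$ is a $(\cG_u)$-martingale with $N_0=0$ and $N_1=x$.

\begin{lemma}\label{lem:identity}
We have $\beta\,\E[xB_1]+\E\,h(M_\tau)=\Par$ and $\E\,h(M_\tau)\le\E\,h(M_q)$.
\end{lemma}
\begin{proof}
On $[q,1]$ we have $\E\,\Phi_{zz}(u,X_u)=1-\Gamma(u)$ and $\frac{\de}{\de u}\E\,h(M_u)=-\frac{\beta^2}{2}(1-\Gamma(u))$. Since $p(u)(1-\Gamma(u))=1-u$, we obtain
\begin{align*}
\E[xB_1]&=\beta\int_0^1p(u)\,\E\,\Phi_{zz}(u,X_u)\,\de u=\E[M_qB_q]+\frac\beta2(1-q)^2\,,\\
\E\,h(M_\tau)&=\E\,h(M_q)-\frac{\beta^2}{2}\int_q^1p(u)(1-\Gamma(u))\,\de u=\E\,h(M_q)-\frac{\beta^2}{4}(1-q)^2\,.
\end{align*}
Let $\mathcal I=\beta^2\int_0^qu\,\zeta(u)\,\de u$. It\^o's formula and the identity $\Gamma(u)=u$ on $[0,q]$ give
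\[
\E\,\Phi(q,X_q)=\Phi(0,0)+\mathcal I/2\,,\qquad \E[X_qM_q]=\beta\,\E[M_qB_q]+\mathcal I\,.
\]
Since $h(M_q)=\Phi(q,X_q)-\beta^2(1-q)/2-X_qM_q$, it follows that
\[
\beta\,\E[xB_1]+\E\,h(M_\tau)=\Phi(0,0)-\frac{\mathcal I}2-\frac{\beta^2}{2}(1-q)+\frac{\beta^2}{4}(1-q)^2=\Phi(0,0)-\frac{\mathcal I}2-\frac{\beta^2}{2}\int_q^1u\,\de u=\Par\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:increments}
Let $\Delta_k=N_{u_k}-N_{u_{k-1}}$ and $g_k=\delta^{-1/2}(B_{u_k}-B_{u_{k-1}})$. Define
\[
V_k=\E[\Delta_k^2\,|\,\cG_{u_{k-1}}]\,,\qquad c_k=\E[\Delta_kg_k\,|\,\cG_{u_{k-1}}]\,,\qquad e_k=\sqrt\delta\,\E\,c_k\,.
\]
Then
\[
\E V_k=\delta\,,\qquad V_k\le\frac{2\ob^2}{\ell_k}\,,\qquad 0\le c_k\le\beta\sqrt\delta\,,\qquad e_k\le\frac{\beta\delta\,\ell_k}{K}\,,\qquad\sum_{k=1}^Ke_k=\E[xB_1]\,.
\]
\end{lemma}
\begin{proof}
The first and last claims follow from the martingale property and $\E N_u^2=u$. The function $p(u)/(1-u)=1/(1-\Gamma(u))$ is nondecreasing, so $\P(\tau\le u_k\,|\,\tau>u_{k-1})\le1/\ell_k$. By \eqref{eq:Ndecomp}, $V_k\le\beta^2\delta+1/\ell_k\le2\ob^2/\ell_k$. Again by \eqref{eq:Ndecomp},
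\[
\sqrt\delta\,c_k=\E\Big[\int_{u_{k-1}}^{u_k}\beta\,\Phi_{zz}(u,X_u)\one\{\tau>u\}\,\de u\ \Big|\ \cG_{u_{k-1}}\Big]\in[0,\beta\delta]\,.
\]
Finally, Theorem \ref{thm:known}(b) gives $\E\,\Phi_{zz}(u,X_u)=1-\Gamma(1)+\int_u^1\zeta(v)\Gamma'(v)\,\de v\le1-\Gamma(u)$. Thus $e_k\le\beta\int_{u_{k-1}}^{u_k}(1-u)\,\de u\le\beta\delta\ell_k/K$.
\end{proof}

\section{Analysis of the sampling algorithm and proof of Theorem \ref{thm:kl}}\label{sec:analysis}

Sections \ref{sec:cond} and \ref{sec:free} bound $\KL(\nu_{\bA,\omega}\|\mu_{\bA})$. Since $\bS\bA\bS\sim\GOE(n)$ is independent of $\bS$, we may take $\bS=\bI_n$ there. Section \ref{sec:cover} converts this bound into a covering property, and Section \ref{sec:proofkl} concludes.

\subsection{Gaussian conditioning}\label{sec:cond}

We equip the symmetric matrices with the norm $|\ba|^2=\frac n2\|\ba\|_F^2$. Then $\GOE(n)$ is the standard Gaussian measure, which we denote by $\gamma$. Let $\Theta$ collect the bridges and all the $\tau_i$ and $U_i$, and set
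\[
\bA_k=\frac1{\sqrt n}\sum_{j\le k}\big(\bv_j(\bPi_j\bg_j)^\top+(\bPi_j\bg_j)\bv_j^\top\big)\,,\qquad\bA_0=0\,.
\]

\begin{lemma}\label{lem:cond}
Given $\Theta$, the vectors $\bg_1,\dots,\bg_K$ are i.i.d.\ $\normal(0,\bI_n)$, and $\E[\bA\,|\,\Theta,\bg_1,\dots,\bg_k]=\bA_k$.
\end{lemma}
\begin{proof}
The spaces $\cV_k=\{\bv_k\bw^\top+\bw\bv_k^\top:\bw\in\mathrm{range}(\bPi_k)\}$ are mutually orthogonal, and the projection of $\bA$ onto $\cV_k$ is $\bA_k-\bA_{k-1}$. Suppose that, given $\Theta,\bg_1,\dots,\bg_{k-1}$, the matrix $\bA-\bA_{k-1}$ is a standard Gaussian vector of $(\cV_1\oplus\dots\oplus\cV_{k-1})^\perp$. This conditioning determines $\cV_k$. So $\bA_k-\bA_{k-1}$ and $\bA-\bA_k$ are conditionally independent standard Gaussian vectors of their respective subspaces, and $\sqrt n\,\bPi_k\bA\bv_k\sim\normal(0,\bPi_k)$. Adding the independent vector $(\bI_n-\bPi_k)\bxi_k$ gives $\bg_k\sim\normal(0,\bI_n)$, conditionally independent of $\bA-\bA_k$. This completes the induction.
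\end{proof}

Consequently, once we average over $\bA$, the $n$ coordinates of the algorithm are exactly i.i.d.\ copies of the process of Section \ref{sec:scalar}. Let $\cF_k$ be generated by the $n$ copies of $\cG_{u_k}$. Then $\m_k$, $\bA_k$, $\bv_{k+1}$ and $\bPi_{k+1}$ are $\cF_k$-measurable, and $\E[\bA\,|\,\cF_k]=\bA_k$. We write $\bD_k=\m_k-\m_{k-1}$, and $V_{k,i},c_{k,i}$ for the $i$-th copies of $V_k,c_k$. Given $\cF_{k-1}$, the pairs $(\Delta_{k,i},g_{k,i})_{i\le n}$ are independent and centered.

\subsection{The free energy of the algorithm}\label{sec:free}

\begin{lemma}\label{lem:energy}
We have $\frac12\,\E\la\m_K,\bA\m_K\ra\ge n\,\E[xB_1]-C\ob^3(n/K+K+\sqrt n)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:cond}, the left side equals $\frac12\E\la\m_K,\bA_K\m_K\ra$. Let $R_k=\la\m_{k-1},\bv_k\ra$. By construction $\bPi_k\m_{k-1}=0$, so
\begin{align}
\la\m_k,\bA_k\m_k\ra-\la\m_{k-1},\bA_{k-1}\m_{k-1}\ra={}&2\la\bD_k,\bA_{k-1}\m_{k-1}\ra+\la\bD_k,\bA_{k-1}\bD_k\ra\nonumber\\
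&+\frac2{\sqrt n}\big(\la\bD_k,\bv_k\ra+R_k\big)\la\bD_k,\bPi_k\bg_k\ra\,.\label{eq:telescope}
\end{align}
The first term has mean zero. We treat the other three in turn.

\emph{The quadratic term.} The entry $(\bA_{k-1})_{ii}$ is a conditional expectation of $A_{ii}$, so its second moment is at most $2/n$. By Lemma \ref{lem:increments}, $\E V_{k,i}^2\le2\ob^2\delta/\ell_k$. Hence
\[
\big|\E\la\bD_k,\bA_{k-1}\bD_k\ra\big|=\Big|\sum_{i=1}^n\E\big[(\bA_{k-1})_{ii}V_{k,i}\big]\Big|\le2\ob\sqrt{n\delta/\ell_k}\,.
\]

\emph{The cross term.} We have $\E\la\bD_k,\bv_k\ra^2=\E\sum_iv_{k,i}^2V_{k,i}\le2\ob^2/\ell_k$. Since the coordinates are independent and $|\Delta_{k,i}|\le2$, we also have $\E[\|\bD_k\|^2\|\bg_k\|^2]\le n^2\delta+4n\le5n^2\delta$. By Cauchy--Schwarz,
\[
\frac1{\sqrt n}\big|\E\big[\la\bD_k,\bv_k\ra\la\bD_k,\bPi_k\bg_k\ra\big]\big|\le4\ob\sqrt{n\delta/\ell_k}\,.
\]
As $\sum_k\sqrt{\delta/\ell_k}\le2$, the quadratic and cross terms contribute $O(\ob\sqrt n)$ in total.

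\emph{The main term.} Let $w_k=\E[\la\bD_k,\bPi_k\bg_k\ra\,|\,\cF_{k-1}]=\sum_i(\bPi_k)_{ii}\,c_{k,i}$. It remains to bound $n^{-1/2}\sum_k\E[R_kw_k]$ from below. Put $t=n\delta$. The $c_{k,i}$ are i.i.d.\ in $[0,\beta\sqrt\delta]$, and $\bI_n-\bPi_k$ has rank $k\le\sqrt n$. Therefore
\begin{equation}\label{eq:w}
\|w_k-n\,\E c_k\|_{L^2}\le\beta\sqrt\delta\,(\sqrt n+k)\le2\beta\sqrt t\,.
\end{equation}
For $k\ge2$ we have $R_k=\|\bPi_{k-1}\bD_{k-1}\|$, and $\bPi_{k-1}$ is $\cF_{k-2}$-measurable. Thus
\[
t\ge\E R_k^2=t-\E\sum_{i=1}^n(\bI_n-\bPi_{k-1})_{ii}V_{k-1,i}\ge t-\frac{2\ob^2K}{\ell_k}\,,\qquad\E R_k^4\le\E\|\bD_{k-1}\|^4\le t^2+4t\,.
\]
The inequality $z\ge(3z^2-z^4)/2$, valid for $z\ge0$, applied to $z=R_k/\sqrt t$ gives
\[
\E R_k\ge\sqrt t\,\Big(1-\frac{5\ob^2K}{\ell_k\,t}\Big)\,.
\]
Combining this with \eqref{eq:w} and $e_k\le\beta\delta\ell_k/K$, we get
\[
\frac{\E[R_kw_k]}{\sqrt n}\ge\sqrt n\,\E c_k\,\E R_k-\frac{2\beta t}{\sqrt n}\ge ne_k-5\ob^3-2\beta\delta\sqrt n\,.
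\]
For $k=1$ we have $R_1=0$ and $ne_1\le\beta n/K$. Summing over $k$ and using $\sum_ke_k=\E[xB_1]$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:forward}
Given $(\bA,\omega,\bx)$, the probability $\nu_{\bA,\omega}(\bx)$ can be computed at the cost of one run of Algorithm \ref{alg:pin}. Moreover, for $2\le K\le\sqrt n$,
\begin{equation}\label{eq:D}
\E\,\KL(\nu_{\bA,\omega}\,\|\,\mu_{\bA})\le D:=C\ob^4\,\frac nK\,.
\end{equation}
\end{proposition}
\begin{proof}
Write $M_i$ for the $i$-th copy of $M$. If $\tau_i\in(u_{k-1},u_k]$, then $M_i(\tau_i)$ is determined by $\bA$, $\omega$, and the spins pinned up to time $u_{k-1}$. By the chain rule,
\begin{equation}\label{eq:product}
\nu_{\bA,\omega}(\bx)=\prod_{i=1}^n\frac{1+x_iM_i(\tau_i)}2\,,
\end{equation}
where the $M_i(\tau_i)$ are computed by running the algorithm with each spin $j$ pinned to the given value $x_j$. This proves the first claim. It also shows that the expected entropy of $\nu_{\bA,\omega}$ is $n\,\E\,h(M_\tau)$. Hence
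\begin{equation}\label{eq:gibbs}
\E\,\KL(\nu_{\bA,\omega}\,\|\,\mu_{\bA})=\E\log Z(\bA)-\E\,H_{\bA}(\m_K)-n\,\E\,h(M_\tau)\,.
\end{equation}
Now apply Theorem \ref{thm:known}(a) and Lemmas \ref{lem:identity} and \ref{lem:energy}, noting that $K\le\sqrt n\le n/K$.
\end{proof}

\subsection{Covering the Gibbs measure}\label{sec:cover}

Fix $s\in(0,1)$. Let $\bY=\sqrt{1-s}\,\bA+\sqrt s\,\bW$ with $\bW\sim\gamma$ independent, and define
\[
T_s\varphi(\by)=\E\,\varphi\big(\sqrt{1-s}\,\by+\sqrt s\,\bW\big)\,.
\]
For functions of $(\ba,\bx)$, the operator $T_s$ acts on the first argument. It is self-adjoint in $L^2(\gamma)$. The matrix \eqref{eq:noise} satisfies $\E[\varphi(\bA')\,|\,\bA]=T_sT_s\varphi(\bA)$.

We consider two laws for $(\bA,\omega,\bY,\bx)$, which agree on the first three coordinates. Given these coordinates, $\bx\sim\mu_{\bA}$ under $\P$, and $\bx\sim\nu_{\bA,\omega}$ under $\Q$. By \eqref{eq:D} and data processing, any event $\cE$ satisfies $D\ge\Q(\cE)\log(1/\P(\cE))-\log2$. In particular,
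\begin{equation}\label{eq:transfer}
\Q(\cE)\ge1/2\quad\Longrightarrow\quad\P(\cE)\ge e^{-2D}/4\,.
\end{equation}

Call $\varphi(\ba,\bx)$ \emph{gauge invariant} if $\varphi(\bS\ba\bS,\bS\bx)=\varphi(\ba,\bx)$ for all diagonal sign matrices $\bS$. The function $f(\ba,\bx)=\mu_{\ba}(\bx)$ is gauge invariant, so $\bx$ is uniform under $\P$. Given $\bx$, the matrices $\bA$ and $\bY$ have densities $2^nf$ and $2^nT_sf$ with respect to $\gamma$, and
\begin{equation}\label{eq:bayes}
\E_{\P}\big[\varphi(\bA,\bx)\,\big|\,\bY,\bx\big]=\frac{T_s(f\varphi)}{T_sf}(\bY,\bx)\,.
\end{equation}
The map $\ba\mapsto H_{\ba}(\bx)$ is linear with norm $\beta\sqrt{n/2}$. Hence $\log f(\ba,\bx)=H_{\ba}(\bx)-\log Z(\ba)$ is concave and $\beta\sqrt{2n}$-Lipschitz in $\ba$.

The next lemma upgrades a lower bound that holds with small probability to one that holds with high probability.

\begin{lemma}\label{lem:spread}
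Let $\varphi$ be gauge invariant with values in $[0,1]$. Suppose that $\P(T_s\varphi(\bY,\bx)\ge e^{-L})\ge e^{-D'}$. Then, for every $r\ge0$,
\[
\P\Big(T_s\varphi(\bY,\bx)<\exp\big\{-2L-4(D'+r)/s\big\}\Big)\le e^{-r}\,.
\]
\end{lemma}
\begin{proof}
Fix $\bx$. Let $\pi$ be the law of $\bY$ given $\bx$, and let $G=\{\by:T_s\varphi(\by,\bx)\ge e^{-L}\}$. By gauge invariance, $\pi(G)$ does not depend on $\bx$, so $\pi(G)\ge e^{-D'}$. By Pr\'ekopa's theorem $T_sf$ is log-concave. The Lebesgue density $\varrho$ of $\pi$ therefore satisfies
\[
\varrho\Big(\frac{\by+\by'}2\Big)^2\ge\varrho(\by)\varrho(\by')\,e^{|\by-\by'|^2/4}\,.
\]
As in Maurey \cite{Mau91}, the Pr\'ekopa--Leindler inequality gives $\int e^{\mathrm{dist}(\by,G)^2/4}\,\pi(\de\by)\le1/\pi(G)$. Thus $\mathrm{dist}(\bY,G)^2\le4(D'+r)$ with probability at least $1-e^{-r}$. Finally, a Gaussian change of measure and Cauchy--Schwarz give, for all $\by,\by'$,
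\[
T_s\varphi(\by',\bx)^2\le e^{|\by-\by'|^2/s}\,T_s(\varphi^2)(\by,\bx)\le e^{|\by-\by'|^2/s}\,T_s\varphi(\by,\bx)\,.
\]
Take $\by=\bY$ and optimize over $\by'\in G$.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $r\ge0$ and $L=C\big(\ob^2sn+(D+r)/s\big)$. Draw $\bA\sim\GOE(n)$ and $\bx\sim\mu_{\bA}$. Then draw $\bA'$ as in \eqref{eq:noise} and a seed $\omega$, using fresh randomness. With probability at least $1-2e^{-r}$ over $(\bA,\bx)$,
\begin{equation}\label{eq:cover}
\P\Big(\nu_{\bA',\omega}(\bx)\ge e^{-L}\mu_{\bA}(\bx)\ \Big|\ \bA,\bx\Big)\ge e^{-L}\,.
\end{equation}
\end{proposition}
\begin{proof}
Let $\psi(\ba,\bx)$ be the probability over $\omega$ that $\nu_{\ba,\omega}(\bx)\ge\mu_{\ba}(\bx)/2$. The random signs in the seed make $\psi$ gauge invariant. The event $\{\nu_{\bA,\omega}(\bx)<\mu_{\bA}(\bx)/2\}$ has $\Q$-probability at most $1/2$. Hence \eqref{eq:transfer} gives
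\[
\E_{\P}\,\psi(\bA,\bx)\ge2\kappa\,,\qquad\kappa:=e^{-2D}/8\,.
\]
By \eqref{eq:bayes}, the ratio $T_s(f\psi)/T_sf$ at $(\bY,\bx)$ lies in $[0,1]$ and has mean at least $2\kappa$. It is therefore at least $\kappa$ with $\P$-probability at least $\kappa$.

Gaussian concentration for $\log f$ and Jensen's inequality give
\[
T_s(f^2)\le\exp\{2T_s\log f+4\beta^2sn\}\le e^{4\beta^2sn}(T_sf)^2\,.
\]
Since $T_s(f\psi)^2\le T_s(f^2)\,T_s\psi$, we conclude that
\[
\P\big(T_s\psi(\bY,\bx)\ge\kappa^2e^{-4\beta^2sn}\big)\ge\kappa\,.
\]
Lemma \ref{lem:spread} now yields $\P(T_s\psi(\bY,\bx)<e^{-L_0})\le e^{-r}$, where $L_0=C(\ob^2sn+(D+r)/s)$. By Markov's inequality, with probability at least $1-2e^{-r}$ over $(\bA,\bx)$ this event has conditional probability at most $1/2$. For such $(\bA,\bx)$,
\begin{equation}\label{eq:cover1}
\P\Big(\nu_{\bA',\omega}(\bx)\ge\mu_{\bA'}(\bx)/2\ \Big|\ \bA,\bx\Big)=T_sT_s\psi(\bA,\bx)\ge e^{-L_0}/2\,.
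\end{equation}

It remains to compare $\mu_{\bA'}$ with $\mu_{\bA}$. We have $1/\mu_{\bA'}(\bx)=\sum_{\bx'}e^{H_{\bA'}(\bx')-H_{\bA'}(\bx)}$, and $H_{\bW}(\bx')-H_{\bW}(\bx)$ has variance at most $\beta^2n$. Using H\"older's inequality in the second step,
\[
\E\Big[\frac{\mu_{\bA}(\bx)}{\mu_{\bA'}(\bx)}\ \Big|\ \bA,\bx\Big]\le e^{\beta^2sn}\,\mu_{\bA}(\bx)^s\sum_{\bx'}\mu_{\bA}(\bx')^{1-s}\le e^{\beta^2sn}\,2^{sn}\le e^{2\ob^2sn}\,.
\]
So $\mu_{\bA}(\bx)/\mu_{\bA'}(\bx)>4e^{L_0+2\ob^2sn}$ with conditional probability at most $e^{-L_0}/4$. Together with \eqref{eq:cover1}, this proves \eqref{eq:cover}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kl}}\label{sec:proofkl}

We have $\mu^{\salg}_{\bA}=\E[\nu_{\bA',\omega}\,|\,\bA]$. For every $r\ge0$, Proposition \ref{prop:cover} shows that
\[
\log\frac{\mu_{\bA}(\bx)}{\mu^{\salg}_{\bA}(\bx)}\le C\Big(\ob^2sn+\frac{D+r}s\Big)
\]
with probability at least $1-2e^{-r}$ when $\bx\sim\mu_{\bA}$. Integrating over $r$ gives $\E\,\KL(\mu_{\bA}\|\mu^{\salg}_{\bA})\le C(\ob^2sn+D/s)$.

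For the other direction, let $\bx\sim\nu_{\bA',\omega}$. The matrices $\bA$ and $\bA'$ have the same law, and $\E[\bA\,|\,\bA',\bx]=(1-s)\bA'$. By convexity of relative entropy,
\[
\E\,\KL(\mu^{\salg}_{\bA}\|\mu_{\bA})\le\E\,\KL(\nu_{\bA',\omega}\|\mu_{\bA})=\E\,\KL(\nu_{\bA',\omega}\|\mu_{\bA'})+s\,\E\,H_{\bA'}(\bx)\le D+C\beta sn\,,
\]
where we used $\E\|\bA'\|_{\rm op}\le C$. For $s=K^{-1/2}$, both bounds are at most $C\ob^4n/\sqrt K$. Each of the $K$ iterations costs $O(n^2)$, in addition to the scalar simulation of Appendix \ref{app:euler}. \qed

\section{Sampling in total variation}\label{sec:tv}

\subsection{Importance resampling: Proof of Theorem \ref{thm:tv}}

If $\ob\ge n^{1/12}$, or if $n$ is bounded, then enumerating $\Sigma_n$ is within the time limit. Otherwise take
\[
K=\lfloor\sqrt n\rfloor\,,\qquad s=\ob\,n^{-1/4}\,,\qquad r=4\sqrt n\,.
\]
Then $D\le C\ob^4\sqrt n$, and Proposition \ref{prop:cover} holds with $L=C\ob^3n^{3/4}$. Set $J=\lceil ne^L\rceil$, $\Lambda=Je^L$ and $J'=\lceil\Lambda e^r\rceil$. Algorithm \ref{alg:tv} draws $J'$ samples and evaluates $JJ'$ probabilities, so its complexity is $\exp(C\ob^3n^{3/4})$.

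Define $\mathsf w(\bx)=\mu_{\bA}(\bx)/\bar\nu(\bx)\in(0,\infty]$ and $\eta=\mu_{\bA}(\mathsf w>\Lambda)$. Suppose that $(\bA,\bx)$ satisfies \eqref{eq:cover}. Then, with probability at least $1-e^{-n}$, some $j\le J$ has $\nu_{\bA'_j,\omega_j}(\bx)\ge e^{-L}\mu_{\bA}(\bx)$, and in that case $\mathsf w(\bx)\le\Lambda$. Therefore
\begin{equation}\label{eq:eta}
\E\,\eta\le2e^{-r}+e^{-n}\,.
\end{equation}

Now condition on $\bA$ and $\bar\nu$. The weights used by the algorithm are $Z(\bA)\mathsf w(\bx^j)$, and $\E\,\mathsf w(\bx^j)\le1$. If $\mathsf w(\bx)\le\Lambda$, Jensen's inequality shows that the output equals $\bx$ with probability
\[
J'\,\bar\nu(\bx)\ \E\Big[\frac{\mathsf w(\bx)}{\mathsf w(\bx)+\sum_{j=2}^{J'}\mathsf w(\bx^j)}\Big]\ge\frac{J'\mu_{\bA}(\bx)}{\Lambda+J'}\ge(1-e^{-r})\,\mu_{\bA}(\bx)\,.
\]
So the conditional law of the output is within $\eta+e^{-r}$ of $\mu_{\bA}$ in total variation.

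Next, $\widehat Z/Z(\bA)$ is the average of the $\mathsf w(\bx^j)$. Under $\bar\nu$, the variable $\mathsf w\one\{\mathsf w\le\Lambda\}$ has mean $1-\eta$ and variance at most $\Lambda$, while $\mathsf w\one\{\mathsf w>\Lambda\}$ has mean at most $\eta$. The conditional expectation of $|\widehat Z/Z(\bA)-1|$ is thus at most $\sqrt{\Lambda/J'}+2\eta\le e^{-r/2}+2\eta$. Averaging both bounds and using \eqref{eq:eta} proves the theorem. \qed

\subsection{Down to zero temperature: Proof of Theorem \ref{thm:uniform}}

We now display the inverse temperature, writing $\mu_{\bA,\lambda}$ and $Z_\lambda(\bA)$. Define
\[
E_{\bA}(\bx)=\tfrac12\la\bx,\bA\bx\ra\,,\qquad E^*_{\bA}=\max_{\bx\in\Sigma_n}E_{\bA}(\bx)\,,\qquad\Xi(\lambda)=\log Z_\lambda(\bA)-\lambda E^*_{\bA}\ge0\,.
\]

\begin{lemma}\label{lem:cold}
Let $\lambda>1$, and let $\bx$ be the output of Algorithm \ref{alg:pin} at inverse temperature $\lambda$ with $K=\lfloor\sqrt n\rfloor$. Then
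\[
\E\,\Xi(\lambda)+\lambda\,\E\big[E^*_{\bA}-E_{\bA}(\bx)\big]\le C\big(n/\lambda^2+\lambda^4\sqrt n\big)\,.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:D} and \eqref{eq:gibbs}, the left side is at most $D+n\,\E\,h(M_\tau)$. Apply Lemmas \ref{lem:slope} and \ref{lem:identity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $b=n^{1/15}$. For $\beta\le b$, Theorem \ref{thm:tv} has complexity $\exp(Cn^{19/20})$. Suppose that $\beta>b$, and set
\[
K=\lfloor\sqrt n\rfloor\,,\qquad s=n^{-3/40}\,,\qquad r=n^{7/8}\,,\qquad\cH=\{\bx:\mu_{\bA,b}(\bx)\ge e^{-r}\}\,.
\]
We will show that $\cH$ carries almost all of $\mu_{\bA,\beta}$, and that we can compute a list containing $\cH$. The algorithm then samples from $\mu_{\bA,\beta}$ conditioned on the list.

\emph{The mass of $\cH$.} This set is a superlevel set of $E_{\bA}$, so $\mu_{\bA,\beta}(\cH)$ is nondecreasing in $\beta$. Hence
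\[
\mu_{\bA,\beta}(\cH^c)\le\mu_{\bA,b}(\cH^c)\le e^{-r/2}\sum_{\bx}\mu_{\bA,b}(\bx)^{1/2}\le e^{\Xi(b/2)-r/2}\,.
\]
By Lemma \ref{lem:cold}, $\E\,\Xi(b/2)\le Cn^{13/15}=o(r)$. So $\mu_{\bA,\beta}(\cH^c)\to0$ in probability, uniformly over $\beta>b$.

\emph{Listing $\cH$.} We use Section \ref{sec:cover} at inverse temperature $b$, where $D\le Cn^{23/30}\le Cr$. The function $\varphi(\ba,\bx)=\E_\omega\,\nu_{\ba,\omega}(\bx)$ is gauge invariant. Under $\Q$, the conditional law of $\bx$ given $\bY$ is $T_s\varphi(\bY,\cdot)$. Let $\lambda=n^{1/40}$. Comparing this conditional law with $\mu_{\bY,\lambda}$ by Gibbs' inequality, and using $\bY\sim\gamma$, we get
\begin{align*}
\E_{\Q}\log\frac1{T_s\varphi(\bY,\bx)}&\le\E\log Z_\lambda(\bA)-\lambda\sqrt{1-s}\ \E_{\Q}\,E_{\bA}(\bx)\\
&\le\E\,\Xi(\lambda)+\lambda\,\E_{\Q}\big[E^*_{\bA}-E_{\bA}(\bx)\big]+C\lambda sn\le Cn^{19/20}\,.
\end{align*}
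The last step uses Lemma \ref{lem:cold} at both $\lambda$ and $b$. By Markov's inequality and \eqref{eq:transfer},
\[
\P\big(T_s\varphi(\bY,\bx)\ge e^{-Cn^{19/20}}\big)\ge e^{-2D}/4\,.
\]
Since $r/s=n^{19/20}$, Lemma \ref{lem:spread} with $2r$ in place of $r$ provides $L=Cn^{19/20}$ such that
\[
\E\sum_{\bx}\mu_{\bA,b}(\bx)\,\one\big\{T_s\varphi(\bY,\bx)<e^{-L}\big\}\le e^{-2r}\,.
\]
Each point of $\cH$ has mass at least $e^{-r}$. So, with probability at least $1-e^{-r}$ over $(\bA,\bY)$, \emph{every} $\bx\in\cH$ satisfies $T_s\varphi(\bY,\bx)\ge e^{-L}$.

The algorithm draws $\bY$ once. It then makes $\lceil ne^L\rceil$ independent runs of Algorithm \ref{alg:pin} at inverse temperature $b$, each on a fresh matrix $\sqrt{1-s}\,\bY+\sqrt s\,\bW_j$. Given $(\bA,\bY)$, the outputs are i.i.d.\ with law $T_s\varphi(\bY,\cdot)$. By a union bound, they include all of $\cH$ except with probability $e^{-r}+2^ne^{-n}$. The total complexity is $\exp(Cn^{19/20})$.
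\end{proof}

\appendix

\section{Discretization of the scalar process}\label{app:euler}

We check that Proposition \ref{prop:forward} and Lemma \ref{lem:cold} remain valid when the diffusions are discretized. These are the only properties of Algorithm \ref{alg:pin} used afterwards, apart from the random signs in the seed.

Fix a mesh $\eps$ dividing $\delta$. Round each $\tau_i$ up to a mesh point. At each mesh time, replace the monotone function $\Phi_z(u,\cdot)$ by a step function with values in $[-1,1]$, with $O(1/\eps)$ pieces and uniform error $\eps$. Replace \eqref{eq:sde} by its Euler scheme, which needs the bridges only at mesh points. We mark the resulting quantities with a tilde. The queries $\bv_k$ are now built from $\tilde\m_{k-1}$.

The proof of Lemma \ref{lem:cond} is unchanged, so $\bB$ is still a Brownian motion. For the analysis, we run the exact processes with the same $(B_i,\tau_i,U_i)$. The drift in \eqref{eq:sde} is bounded by $\beta^2$ and is $\beta^2$-Lipschitz in $z$, and $\zeta(u)$ is monotone. Since $M$ is a martingale and $\Phi_{zz}\le1$, we also have
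\[
|\Phi_z(u,z)-\Phi_z(u',z)|\le\beta^2|u-u'|+\beta|u-u'|^{1/2}\,.
\]
Gronwall's inequality gives $\E|\tilde M_u-M_u|^2\le e^{C\ob^2}\eps$ at mesh times. As $\tau$ is independent of $B$, the same bound holds for $\E|\tilde M_{\tilde\tau}-M_\tau|^2$. The two pinned spins differ with probability $\frac12\E|\tilde M_{\tilde\tau}-M_\tau|$. Taking $\eps$ of order $e^{-C\ob^2}K^{-8}$, we obtain
\[
\max_{k\le K}\E\|\tilde\m_k-\m_k\|^2\le\theta^2n\,,\qquad\E|\tilde M_{\tilde\tau}-M_\tau|^2\le\theta^2\,,\qquad\theta:=K^{-2}\,.
\]
The simulation costs $e^{C\ob^2}K^C$ per coordinate. This is within all the stated time bounds, because Section \ref{sec:tv} runs Algorithm \ref{alg:pin} only at inverse temperatures below $n^{1/12}$.

Now repeat the proof of Lemma \ref{lem:energy} for the exact vectors $\m_k$ and the new queries. Since $\bPi_k\tilde\m_{k-1}=0$, there are two changes. First, \eqref{eq:telescope} acquires the term $2n^{-1/2}\la\m_k,\bv_k\ra\la\bPi_k\m_{k-1},\bg_k\ra$, whose expected absolute value is at most $2\,\E\|\bPi_k\m_{k-1}\|\le2\theta\sqrt n$. Second, $R_k$ differs from $\|\bPi_{k-1}\bD_{k-1}\|$ by at most $3\theta\sqrt n$ in $L^2$. As $0\le w_k\le\beta n$, this changes the main term by at most $3\beta\theta n$. Summed over $k$, these errors are $O(\ob n/K)$. Replacing $\m_K$ by $\tilde\m_K$ changes $\E\la\m_K,\bA\m_K\ra$ by $O(\theta n)$.

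Finally, \eqref{eq:product} holds exactly with $\tilde M_i(\tilde\tau_i)$ in place of $M_i(\tau_i)$. Since $|h(m)-h(m')|\le C|m-m'|^{1/2}$, the expected entropy changes by $O(n\sqrt\theta)=O(n/K)$. All of these errors are absorbed in the constant in \eqref{eq:D}.

\end{document}
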